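\documentclass[a4paper,twoside,10pt,reqno]{amsart}
\usepackage[cm,headings]{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[final]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{question}{Question}

\newcommand\setsep{;\ }
\newcommand\mc{\mathcal}
\newcommand\abs[1]{\mathopen|#1\mathclose|}
\newcommand\norm[1]{\mathopen\|#1\mathclose\|}
\newcommand\de{\delta}
\newcommand\om{\omega}
\newcommand\Om{\Omega}
\newcommand\N{{\mathbb N}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\E{{\mathbb E}}
\newcommand{\Id}{I\!d}
\newcommand\Lip{\mathrm{Lip}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Failure of the approximation property for spaces of Lipschitz functions on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
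\begin{abstract}
We prove that the Banach space of Lipschitz functions on the plane fails the approximation property, and even the compact approximation property.
The same is true for Lipschitz functions on $\Z^2$, on the Sierpiński carpet, and on a suitable convergent sequence in the plane.
It follows that the Lipschitz functions on a normed space form a space with the approximation property only in dimension at most one.

In the last section we obtain the same conclusion for the Sobolev spaces $W^{k,\infty}$ of every order on any planar domain.
\end{abstract}
\maketitle

\section*{Introduction}

Let $M$ be a metric space with a base point $0$.
The real Lipschitz functions on $M$ that vanish at $0$, normed by the best Lipschitz constant, form a Banach space $\Lip_0(M)$, the dual of the Lipschitz-free space $\mc F(M)$.
Much is known about the approximation properties of $\mc F(M)$.
The space $\mc F(X)$ has the metric approximation property if $X$ is a finite-dimensional normed space or $\ell_2$, \cite{GK}, and $\mc F(M)$ has the bounded approximation property whenever $M$ is doubling, \cite{LP}.
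In the other direction, there are compact spaces $M$ for which $\mc F(M)$ fails the approximation property, \cite{GO}, \cite{HLP}, and a recent preprint \cite{O} announces a uniformly discrete $M$ for which $\mc F(M)$ fails the bounded approximation property.

Far less is known about the duals.
The counterexamples of \cite{GO} and \cite{HLP} carry over to $\Lip_0(M)$, since the approximation property passes to preduals, but by \cite{LP} no example of this kind can be doubling.
On the line we have $\Lip_0(\R)=L_\infty$, which has the approximation property.
The space $\Lip_0(\R^2)$ is not isomorphic to $L_\infty$, see \cite{K} and \cite{NS}, and to our knowledge the approximation problem for it has remained open.
It is known that the related non-separable spaces $BMO$ and $BV(\R^n)$ have the bounded approximation property, \cite{J}, \cite{ACPP}.
Godefroy asked whether $\Lip_0(\ell_2)$ has the approximation property, see \cite{HR}.
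The plane is the decisive case here, because $\Lip_0(\R^2)$ is isomorphic to a complemented subspace of $\Lip_0(X)$ for every normed space $X$ of dimension at least two.
We show that the answer is negative already for the plane.

Let us say that $(M,\rho)$ \emph{contains the finite subsets of $(P,\sigma)$ uniformly} if there is $C\ge1$ such that for each finite $S\subset P$ there are $s>0$ and $\varphi\colon S\to M$ with
\begin{equation}\label{e:embed}
s\,\sigma(p,p')\le\rho\bigl(\varphi(p),\varphi(p')\bigr)\le Cs\,\sigma(p,p')\qquad\text{for all $p,p'\in S$.}
\end{equation}
Products of metric spaces are given the sum metric.

\begin{theorem}\label{t:main}
The space $\Lip_0(\R^2)$ fails the compact approximation property.
More generally, so does $\Lip_0(M)$ whenever $M$ contains the finite subsets of $[0,1]\times E$ uniformly for some non-empty metric space $E$ without isolated points.
\end{theorem}

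This follows from Theorems~\ref{t:Z} and~\ref{t:complemented}.
Examples are listed in Corollary~\ref{c:examples}, and Corollary~\ref{c:groups} characterises the hyperbolic groups among the CAT(0) groups.
The construction also works for higher derivatives.

\begin{theorem}\label{t:sobolev}
Let $k\ge1$ and let $V$ be a non-empty open subset of $\R^2$, or more generally of $\R^n$, $n\ge2$.
Then $W^{k,\infty}(V)$ fails the compact approximation property.
\end{theorem}

One step uses the idea by which Cúth and Johanis \cite{CJ}, improving on \cite{CDW}, embedded $\ell_\infty$ isometrically into $\Lip_0(M)$:
choose a sequence of disjoint balls and use the fact that the norms of disjointly supported functions do not add up.
In Section~\ref{sec:lip} it glues a sequence of finite-dimensional spaces into a complemented $\ell_\infty$-sum $Z$.
In Section~\ref{sec:Z} a similar estimate lies behind the failure of the approximation property in $Z$, namely that an average of $2^n$ disjointly supported functions bounded by $1$ has norm at most $2^{-n}$.

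The scheme of comparing averaged traces is due to Enflo \cite{E} and Davie \cite{D}, and partitions with small intersections were used for this purpose by Szankowski \cite{S}.
Our partitions consist of graphs of polynomials over finite fields, a standard device, see e.g.\ \cite{NW}.
The summands of $Z$ are spaces of martingales in which every other difference vanishes.
A description of this kind, in terms of alternate levels of the Haar system, was used for diamond graphs in \cite{DKO}.

We do not know whether a positive result is possible for a doubling space other than for the obvious reason.

\begin{question}
Let $M$ be an infinite doubling metric space such that $\Lip_0(M)$ has the approximation property.
Is $\Lip_0(M)$ isomorphic to $\ell_\infty$?
\end{question}

Recall that a Banach space $X$ has the approximation property (AP) if for every compact $\mc K\subset X$ and $\varepsilon>0$ there is a finite-rank operator $T$ on $X$ with $\norm{Tx-x}\le\varepsilon$ for all $x\in\mc K$.
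Allowing compact operators $T$ gives the weaker compact approximation property (CAP).
Both properties are isomorphic invariants and pass to complemented subspaces.
Scalars are real, operators are bounded and linear, $U(p,r)$ is the open ball with centre $p$ and radius $r$, and $\Lip(u)$ is the Lipschitz constant of $u$.
The length of a finite sequence $v$ is $\abs v$, its initial segment of length $t$ is $v|t$, and $vy$ is $v$ followed by $y$.

\section{A space of martingales without the approximation property}\label{sec:Z}

In this section we define the space $Z$ and prove that it fails the CAP (Theorem~\ref{t:Z}).
The main step is Lemma~\ref{l:step}.

Let $A_1,\dotsc,A_m$ be finite sets with at least two elements and equip $\Om=\prod_{t=1}^m(A_t\times A_t)$ with the uniform probability.
We write its points as $\om=(y_1,x_1,\dotsc,y_m,x_m)$, and the words ``before'' and ``after'' refer to this order of the coordinates.
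By $\E_t$ we denote the averaging over the single coordinate $x_t$.
Let $D(A_1,\dotsc,A_m)$ be the space, with the supremum norm, of all functions $h=d_1+\dots+d_m$, where $d_t$ does not depend on the coordinates after $x_t$ and $\E_td_t=0$.
For such $h$ we have
\begin{equation}\label{e:cond}
\E(h\mid y_1,x_1,\dotsc,y_t,x_t)=d_1+\dots+d_t,\qquad\E(h\mid y_1,x_1,\dotsc,x_{t-1},y_t)=d_1+\dots+d_{t-1}.
\end{equation}
In particular, $\norm{d_1+\dots+d_t}\le\norm h$ and $\norm{d_t}\le2\norm h$.
The essential point is that the second conditional expectation does not depend on $y_t$.

We index the coordinates by a tree.
Let $\mc T$ be the set of all sequences $t=(i_1,\dotsc,i_n)$, $n\ge1$, with $1\le i_j\le2^j$.
Thus a node $t$ of length $n$ has the children $t1,\dotsc,t2^{n+1}$.
We order $\mc T$ linearly by the Kleene--Brouwer order: $s$ precedes $t$ if $s$ is a proper extension of $t$, or if $s$ is smaller at the first place where the two differ.
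For $t=(i_1,\dotsc,i_n)$ put
\[
H(t)=\{(i_1,\dotsc,i_{j-1},i)\setsep1\le j\le n,\ 1\le i<i_j\}.
\]
The children of $t$ and the elements of $H(t)$ precede $t$, and $H(ti)=H(t)\cup\{tj\setsep j<i\}$.

Let $K_n$ be the field with $4^n$ elements.
For $N\in\N$ let $D_N$ be the space $D\bigl((K_{\abs t})_{t\in\mc T,\abs t\le N}\bigr)$, the indices being taken in the above order, and let $\Om_N$ be its underlying probability space.
For an infinite set $\mc N\subset\N$ we define
\[
Z=Z_{\mc N}=\Bigl(\sum_{N\in\mc N}D_N\Bigr)_{\ell_\infty}.
\]
We regard the elements of $Z$ as bounded functions on the disjoint union of the sets $\Om_N$, $N\in\mc N$.

Next we attach a label to each node.
The set $(K_{n+1}^2)^{2^{n+1}}$ has at most $(4^n)^{8\cdot2^n}$ elements.
Hence we may fix a one-to-one mapping $\Pi_n$ from this set into the set of non-zero formal polynomials over $K_n$ with zero constant term and of degree at most $9\cdot2^n$.
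For $\om\in\Om_N$ and $\abs t=n\le N$ we define, by downward induction on $n$, a polynomial $p_t=p_t(\om)$ and a \emph{label} $\tau_t=\tau_t(\om)\in K_n^2$ by
\[
p_t=\begin{cases}0&\text{if $n=N$,}\\\Pi_n(\tau_{t1},\dotsc,\tau_{t2^{n+1}})&\text{if $n<N$,}\end{cases}
\qquad\qquad\tau_t=\bigl(x_t,\ y_t+p_t(x_t)\bigr).
\]
The polynomial $p_t$ depends only on the coordinates before $y_t$.
When these are fixed, $(y_t,x_t)\mapsto\tau_t$ is a bijection.
So the labels are independent and uniformly distributed on $\Om_N$.

Let $a=(a_t)\in\prod_{t\in\mc T}K_{\abs t}^2$.
We denote by $e^a_t$ the indicator function of the set $\{\tau_t=a_t\}$, with the convention that $e^a_t=0$ on $\Om_N$ for $N<\abs t$.
Suppose that a bounded function $u$ vanishes on $\Om_N$ for $N<\abs t$, and that on the other sets $\Om_N$ it does not depend on the coordinates after $x_t$.
Then $\Delta_tu=u-\E_tu$ belongs to $Z$ (we let $\E_tu=0$ on $\Om_N$ for $N<\abs t$).
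We put
\[
L^a_t=\prod_{s\in H(t)}e^a_s,\qquad f^a_t=\Delta_t(L^a_te^a_t)\in Z.
\]
Since $L^a_t$ does not depend on $x_t$ and the first entry of $\tau_t$ is $x_t$, we have
\begin{equation}\label{e:rare}
0\le\E_t(L^a_te^a_t)\le4^{-\abs t}.
\end{equation}
The function $f^a_t$ depends only on $a_t$ and on $a_s$, $s\in H(t)$.
Hence $f^{\tau(\om)}_t\in Z$ is well defined for $\om\in\Om_N$ and $\abs t\le N$.
For an operator $T$ on $Z$, $N\in\mc N$, and $n\le N$ we define the averaged trace
\[
\beta^N_n(T)=\operatorname*{Ave}_{\abs t=n}\ \E_{\om\in\Om_N}\bigl(Tf^{\tau(\om)}_t\bigr)(\om).
\]
It is linear in $T$.
Since $f^{\tau(\om)}_t(\om)=1-4^{-\abs t}$, we have $\beta^N_n(\Id)=1-4^{-n}$.

\begin{lemma}\label{l:step}
For each $n\in\N$ there is a finite set $\mc K_n\subset Z$ of elements of norm at most $11\cdot2^{-n}$ such that
\[
\abs{\beta^N_{n+1}(T)-\beta^N_n(T)}\le\max_{h\in\mc K_n}\norm{Th}
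\]
for every operator $T$ on $Z$ and every $N\in\mc N$, $N>n$.
\end{lemma}
\begin{proof}
Fix $t$ with $\abs t=n$, a child $ti$ of $t$, and $a$.
Let $p=\Pi_n(a_{t1},\dotsc,a_{t2^{n+1}})$.
The graphs $\Gamma_c=\{(x,c+p(x))\setsep x\in K_n\}$, $c\in K_n$, form a partition of $K_n^2$.
Let $c$ be such that $a_t\in\Gamma_c$, and let $b$ be the indicator function of $\{\tau_t\in\Gamma_c\}$, equal to $0$ on $\Om_N$ for $N<n$.
Write $L=L^a_t$, $e=e^a_t$, and $P=\prod_{j\le i}e^a_{tj}$.
Then $L^a_{ti}e^a_{ti}=LP$ and $e\le b$.
We define two elements of $Z$ by
\[
r^a_{t,i}=\Delta_t\bigl(L(1-P)b\bigr),\qquad g^a_{t,i}=f^a_{ti}-f^a_t+r^a_{t,i}.
\]

First we show that the function $r^a_{t,i}$ does not contribute to the traces, i.e.\ that for $N>n$
\begin{equation}\label{e:zero}
\E_{\om\in\Om_N}\bigl(Tr^{\tau(\om)}_{t,i}\bigr)(\om)=0.
\end{equation}
The function $r^a_{t,i}$ depends on $a$ only through $c$ and the values of $a$ on $H(t)$ and on the children of $t$.
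If $a=\tau(\om)$, then these values are determined by the coordinates $\om'$ of $\om$ before $y_t$, while $p=p_t(\om)$ and so $c=y_t$.
Thus we may write $r^{\tau(\om)}_{t,i}=r_{\om',y_t}$.
The graphs $\Gamma_c$ form a partition and $L(1-P)$ does not depend on $x_t$, hence $\sum_{y\in K_n}r_{\om',y}=0$ in $Z$.
For $h\in Z$ consider the average of $h|_{\Om_N}$ over the coordinates after $y_t$.
By~\eqref{e:cond} it depends only on $\om'$, and we denote it by $\Lambda_{\om'}(h)$.
The left-hand side of~\eqref{e:zero} is then equal to
\[
\E_{\om'}\,4^{-n}\sum_{y\in K_n}\Lambda_{\om'}(Tr_{\om',y})=\E_{\om'}\,4^{-n}\Lambda_{\om'}\Bigl(T\sum_{y\in K_n}r_{\om',y}\Bigr)=0.
\]

Next we claim that everywhere
\begin{equation}\label{e:roots}
0\le\E_t\bigl(L(1-P)b\bigr)\le9\cdot2^{-n}.
\end{equation}
Only the points of $\Om_N$, $N\ge n$, at which $P=0$ need to be considered.
At such a point $p_t\ne p$: for $N>n$ because $\Pi_n$ is one-to-one, and for $N=n$ because $p_t=0$.
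Both polynomials have zero constant term, so $y_t+p_t-c-p$ is a non-zero polynomial of degree at most $9\cdot2^n$.
The equality $b=1$ means that $x_t$ is its root.
This happens for at most $9\cdot2^n$ of the $4^n$ values of $x_t$, and~\eqref{e:roots} follows.

Now put
\[
u^a_{t,i}=LP-Le+L(1-P)b=L\bigl(P(1-e)+(1-P)(b-e)\bigr).
\]
By~\eqref{e:rare} and~\eqref{e:roots} we have $\abs{g^a_{t,i}-u^a_{t,i}}\le4^{-n-1}+4^{-n}+9\cdot2^{-n}\le10\cdot2^{-n}$.
Moreover, $0\le u^a_{t,i}\le L^a_t(1-e^a_t)$, as $e\le b\le1$.
Let $v$ be a node of length $n-1$ (the empty sequence if $n=1$).
If $j<j'$, then $vj\in H(vj')$ and so $L^a_{vj'}\le e^a_{vj}$.
Therefore the functions $u^a_{vj,i}$, $j=1,\dotsc,2^n$, have \emph{disjoint supports}, and consequently
\[
h^a_{v,i}=2^{-n}\sum_{j=1}^{2^n}g^a_{vj,i}\in Z\qquad\text{satisfies}\qquad\norm{h^a_{v,i}}\le2^{-n}+10\cdot2^{-n}.
\]
Let $\mc K_n$ be the set of all the functions $h^a_{v,i}$.
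It is finite, since they depend only on $a_s$ with $\abs s\le n+1$.
By~\eqref{e:zero},
\[
\beta^N_{n+1}(T)-\beta^N_n(T)=\operatorname*{Ave}_{t,i}\ \E_{\om\in\Om_N}\bigl(Tg^{\tau(\om)}_{t,i}\bigr)(\om)=\operatorname*{Ave}_{v,i}\ \E_{\om\in\Om_N}\bigl(Th^{\tau(\om)}_{v,i}\bigr)(\om),
\]
which gives the required estimate.
\end{proof}

\begin{lemma}\label{l:compact}
If $T$ is a compact operator on $Z$, then $\beta^N_N(T)\to0$ as $N\to\infty$, $N\in\mc N$.
\end{lemma}
\begin{proof}
Let $\varepsilon>0$.
As $T^*$ is compact, there are $\phi_1,\dotsc,\phi_l\in Z^*$ such that $\norm{Th}\le\varepsilon\norm h+\sum_j\abs{\phi_j(h)}$ for every $h\in Z$.
Fix $t$ with $\abs t=N$, fix $a_s$ for $s\in H(t)$, and let $a_t$ run through its $16^N$ values.
The corresponding functions $L^a_te^a_t$ have disjoint supports.
Hence $\norm{\sum_{a_t}\pm f^a_t}\le2$ for every choice of signs, and so $\sum_{a_t}\abs{\phi_j(f^a_t)}\le2\norm{\phi_j}$.
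Since $\norm{f^a_t}\le1$ and the labels are independent and uniformly distributed,
\[
\abs{\beta^N_N(T)}\le\operatorname*{Ave}_{\abs t=N}\ \E_{\om\in\Om_N}\norm{Tf^{\tau(\om)}_t}\le\varepsilon+2\cdot16^{-N}\sum_{j=1}^l\norm{\phi_j}.\qedhere
\]
\end{proof}

\begin{theorem}\label{t:Z}
For every infinite $\mc N\subset\N$ the space $Z_{\mc N}$ fails the CAP.
\end{theorem}
\begin{proof}
The set $\mc K=\{0\}\cup\{f^a_t\setsep\abs t=1,\ a\text{ arbitrary}\}\cup\bigcup_{n}n^2\mc K_n$ is compact, since it consists of a null sequence and its limit.
Suppose that an operator $T$ satisfies $\norm{Th-h}\le\frac16$ for all $h\in\mc K$.
Then $\abs{\beta^N_1(T-\Id)}\le\frac16$, and Lemma~\ref{l:step} applied to $T-\Id$ gives
\[
\abs{\beta^N_N(T-\Id)}\le\frac16\Bigl(1+\sum_{n=1}^\infty\frac1{n^2}\Bigr)\le\frac12\qquad\text{for every $N\in\mc N$.}
\]
As $\beta^N_N(\Id)\ge\frac34$, we get $\beta^N_N(T)\ge\frac14$.
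By Lemma~\ref{l:compact}, $T$ is not compact.
\end{proof}

\section{\texorpdfstring{Complemented embedding of $Z$ into $\Lip_0(M)$}{Complemented embedding of Z into Lip0(M)}}\label{sec:lip}

To obtain Theorem~\ref{t:main} we realise the elements of $D(A_1,\dotsc,A_m)$ as horizontal derivatives of Lipschitz functions on $[0,1]\times E$.
The coordinates $x_t$ are read off from the horizontal position and the coordinates $y_t$ from the vertical one.
A Lipschitz function has almost the same increment over two long horizontal segments lying close to each other, and this corresponds to the independence of $y_t$ in~\eqref{e:cond}.
Here we need Lemma~\ref{l:skeleton} only for $k=1$; the general case is used in Section~\ref{sec:sob}.

By a \emph{word} we mean an element of $A_1\times\dots\times A_t$, $1\le t\le m$.
Words of length $m$ are called \emph{full}.

\begin{lemma}\label{l:skeleton}
Let $D=D(A_1,\dotsc,A_m)$, $k\in\N$, let $I\subset\R$ be a compact interval of length $\de\in(0,1]$, and let $z_0$ be a point of a metric space $(E,\sigma)$ without isolated points.
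Then there are positive numbers $\eta_1,\dotsc,\eta_m$ and a finite set $G\subset I$, and for each word $v$ a point $z_v\in U(z_0,\de)$ and a linear mapping $h\mapsto F_v$ from $D$ into $W^{k,\infty}(\R)$, with the following properties.
\begin{itemize}
\item[(a)] $\eta_1\le\de$ and $\eta_{t+1}\le\eta_t/2$.
If $w$, $w'$ are words of length at least $t$, then $\sigma(z_{w|t},z_w)\le\eta_t/2$, and $\sigma(z_w,z_{w'})\ge4\eta_t$ whenever $w|t\ne w'|t$.
\item[(b)] If $\abs v=t$, then $F_v$ vanishes outside $I$, $\norm{F_v^{(j)}}_\infty\le2^{-t}\eta_t^k\norm h$ for $0\le j<k$, and $\norm{\sum_{l\le t}F^{(k)}_{v|l}}_\infty\le\norm h$.
\item[(c)] Put $S=G\times\{z_w\setsep w\text{ full}\}$.
There is a linear mapping $R\colon\R^S\to D$ such that $\norm{Ru}\le3\Lip(u)$ for every $u$, and $Ru=h$ whenever $u(x,z_w)=\sum_{t=1}^mF^{(k-1)}_{w|t}(x)$ for all $(x,z_w)\in S$.
\end{itemize}
\end{lemma}
\begin{proof}
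We proceed by induction on $t$.
Call $I$ the only $0$-cell, put $\ell_0=\eta_0=\de$, and let $U_\emptyset\subset U(z_0,\de)$ be a non-empty open set of diameter at most $\ell_0/(2m)$.
Suppose that the $(t-1)$-cells, of length $\ell_{t-1}$, and non-empty open sets $U_v$, $\abs v=t-1$, are defined.
Each $U_v$ is infinite, so we can pick distinct points $z_{vy}\in U_v$, $y\in A_t$.
Choose $0<\eta_t\le\eta_{t-1}/2$ such that for each $v$ these points are $5\eta_t$-separated.
Divide each $(t-1)$-cell into intervals of a common length $\lambda_t\le2^{-t-1}\eta_t^k$, called $t$-periods.
Divide each $t$-period into $\abs{A_t}^k$ intervals of a common length $\ell_t$, called $t$-cells.
Finally, let $U_{vy}\subset U_v$ be an open neighbourhood of $z_{vy}$ of diameter at most $\min\{\eta_t/2,\ell_t/(2m)\}$.
Then (a) holds.

We label the cells by Prouhet's rule.
Identify $A_t$ with $\Z/q\Z$, where $q=\abs{A_t}$, and number the $t$-cells of each $t$-period from left to right by $0,\dotsc,q^k-1$.
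On the cell number $j$ let $\xi_t$ be equal to the sum, modulo $q$, of the $k$ digits of $j$ in base $q$.
The functions $\xi_1,\dotsc,\xi_m$ are independent and uniformly distributed on $I$.
Further, if $\theta\colon A_t\to\R$ has mean zero, then $\theta\circ\xi_t$ is orthogonal on each $t$-period to all polynomials of degree less than $k$.
Indeed, the variable is an affine function of the $k$ digits and of the position within the cell.
After expanding a polynomial of degree less than $k$ in these variables, each monomial misses some digit, and averaging over this digit annihilates $\theta\circ\xi_t$.

Let $h=d_1+\dots+d_m\in D$ and $v=(y_1,\dotsc,y_t)$.
Let $F_v$ be the function that vanishes to the left of $I$ and whose $k$th derivative equals $d_t(y_1,\xi_1(x),\dotsc,y_t,\xi_t(x))$ for $x\in I$ and $0$ for $x\notin I$.
The functions $\xi_1,\dotsc,\xi_{t-1}$ are constant on $t$-periods.
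By the orthogonality above and Taylor's formula, $F_v,\dotsc,F_v^{(k-1)}$ vanish at the endpoints of all $t$-periods and outside $I$.
Hence $\norm{F^{(j)}_v}_\infty\le2\lambda_t^{k-j}\norm h\le2^{-t}\eta_t^k\norm h$ for $j<k$.
The last estimate in (b) follows from $\norm{d_1+\dots+d_t}\le\norm h$.

Let $G$ be the set of the endpoints of the $m$-cells.
For $u\in\R^S$ and $\om=(y_1,x_1,\dotsc,y_m,x_m)$ put $w=(y_1,\dotsc,y_m)$ and let $R_0u(\om)$ be the average of the slopes
\begin{equation}\label{e:slope}
\frac{u(x'',z_w)-u(x',z_w)}{x''-x'}
\end{equation}
over the $m$-cells $[x',x'']$ on which $\xi_t=x_t$ for all $t$.
Then $\abs{R_0u}\le\Lip(u)$, and $R_0u=h$ for the function $u$ in (c).
Expand $R_0u$ into martingale differences with respect to the coordinates $y_1,x_1,\dotsc,y_m,x_m$, and let $Ru\in D$ be the sum of the differences corresponding to $x_1,\dotsc,x_m$.
If $R_0u\in D$, then $Ru=R_0u$.

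It remains to estimate $\norm{Ru}$.
The value $\E(R_0u\mid y_1,x_1,\dotsc,x_{t-1},y_t)$ is the average of the slopes~\eqref{e:slope} over the full words $w$ extending $(y_1,\dotsc,y_t)$ and over the $(t-1)$-cells $[x',x'']$ on which $\xi_l=x_l$ for all $l<t$.
Whatever $y_t$ is, the points $z_w$ lie in the set $U_{(y_1,\dotsc,y_{t-1})}$, whose diameter is at most $\ell_{t-1}/(2m)$.
So a change of $y_t$ changes this average by at most $\Lip(u)/m$.
Thus the martingale difference corresponding to $y_t$ is bounded by $\Lip(u)/m$, and $\norm{Ru}\le\norm{R_0u}+\abs{\E R_0u}+\Lip(u)\le3\Lip(u)$.
\end{proof}

The next lemma provides the disjoint balls.

\begin{lemma}\label{l:balls}
For each $N\in\N$ let $\mc B_N$ be a family of $N$ open balls in a metric space, with a common radius $r_N>0$ and with $5r_N$-separated centres.
Then there are an infinite set $\mc N\subset\N$ and pairwise disjoint balls $B_N\in\mc B_N$, $N\in\mc N$.
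\end{lemma}
\begin{proof}
Suppose more generally that such families are given for $N$ in an infinite set, and that their cardinalities tend to infinity.
Take two balls $B$, $B'$ from one family $\mc B_N$.
If a ball of another family $\mc B_{N'}$ meets both, then $2r_{N'}\ge3r_N$.
The centres of two such balls would be at distance at most $2r_{N'}+2r_N<5r_{N'}$, so there is at most one.
Hence one of $B$, $B'$, which we call $B_N$, is disjoint from at least $(\abs{\mc B_{N'}}-1)/2$ members of $\mc B_{N'}$ for infinitely many $N'>N$.
We keep only these indices and these members, and repeat the argument.
\end{proof}

\begin{theorem}\label{t:complemented}
Let $E$ be a non-empty metric space without isolated points and suppose that $(M,\rho)$ contains the finite subsets of $[0,1]\times E$ uniformly.
Then there is an infinite $\mc N\subset\N$ such that $Z_{\mc N}$ is isomorphic to a complemented subspace of $\Lip_0(M)$.
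\end{theorem}
\begin{proof}
Let $C$ be the constant in~\eqref{e:embed} and fix $z_0\in E$ and $N\in\N$.
Choose $\de>0$ so small that $[0,1]$ contains $N$ intervals of length $\de$ at mutual distances at least $25C\de$.
Apply Lemma~\ref{l:skeleton} with $D=D_N$ and $k=1$ to each of them.
Let $\varphi$ and $s$ satisfy~\eqref{e:embed} on the union of the resulting $N$ finite sets.

Consider one of these sets $S$, together with the other objects from Lemma~\ref{l:skeleton}.
By McShane's theorem there is a $\frac1s$-Lipschitz function $\pi\colon M\to\R$ with $\pi(\varphi(x,z))=x$ for $(x,z)\in S$.
For a word $v$ of length $t$ put $M_v=\{\varphi(x,z_w)\setsep x\in G,\ w\text{ full},\ w|t=v\}$ and
\[
\chi_v(p)=\min\Bigl\{1,\max\Bigl\{2-\frac{\dist(p,M_v)}{s\eta_t},0\Bigr\}\Bigr\},\qquad p\in M.
\]
By (a), the functions $\chi_v$ corresponding to words of the same length have disjoint supports, and $\chi_v(p)\ne0$ implies that $\chi_{v|l}(p)=1$ for all $l<\abs v$.
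Therefore, for a fixed $p$, the function $\sum_v\chi_v(p)F_v$ is a convex combination of two sums of the form $\sum_{l\le t}F_{v|l}$, one of which may be empty.
By (b) it is $\norm h$-Lipschitz.
For $h\in D_N$ define
\[
Jh(p)=s\sum_v\chi_v(p)F_v(\pi(p)),\qquad p\in M.
\]
Given $p,p'\in M$, at most two words $v$ of each length have $\chi_v(p)\ne\chi_v(p')$.
Using (b) again we get
\[
\abs{Jh(p)-Jh(p')}\le s\norm h\,\abs{\pi(p)-\pi(p')}+s\sum_t2\,\frac{\rho(p,p')}{s\eta_t}\,2^{-t}\eta_t\norm h\le3\norm h\rho(p,p').
\]
For a Lipschitz function $f$ on $M$ put $Qf=R\bigl(\frac1sf\circ\varphi|_S\bigr)$.
Then $\norm{Qf}\le3C\Lip(f)$, and in particular $Q$ annihilates the constants.
Since $Jh(\varphi(x,z_w))=s\sum_tF_{w|t}(x)$ on $S$, (c) gives $QJh=h$.

The diameter of $\varphi(S)$ is at most $3Cs\de$, and $Jh$ vanishes at all points whose distance from $\varphi(S)$ is at least $2s\de$.
Let $B$ be an open ball of radius $r_N=5Cs\de$ centred at a point of $\varphi(S)$.
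Then $Jh$ vanishes outside $B$ and $Qf$ depends only on $f|_B$.
The $N$ balls obtained in this way have $5r_N$-separated centres.

By Lemma~\ref{l:balls} we can choose pairwise disjoint balls $B_N$, $N\in\mc N$, with the corresponding mappings $J_N$ and $Q_N$.
For $(h_N)\in Z_{\mc N}$ let $f=\sum_{N\in\mc N}J_Nh_N$.
The summands have disjoint supports, so at most two of them contribute to any difference $f(p)-f(p')$.
Hence $\Lip(f)\le6\sup_N\norm{h_N}$.
Moreover, $Q_N(f-f(0))=Q_NJ_Nh_N=h_N$.
Thus $(h_N)\mapsto f-f(0)$ is an operator from $Z_{\mc N}$ into $\Lip_0(M)$ with the bounded left inverse $f\mapsto(Q_Nf)_{N\in\mc N}$.
\end{proof}

Together with Theorem~\ref{t:Z} this proves Theorem~\ref{t:main}; for $M=\R^2$ we take $E=[0,1]$.

\begin{corollary}\label{c:examples}
The space $\Lip_0(M)$ fails the CAP in each of the following cases:
\begin{itemize}
\item[(i)] $M$ is a normed space of dimension at least two;
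\item[(ii)] $M$ is a measurable subset of the plane of positive measure;
\item[(iii)] $M=\Z^2$, or $M$ is the convergent sequence $\{0\}\cup\bigl\{2^{-n}\bigl(1+\frac in,\frac jn\bigr)\setsep n\in\N,\ 0\le i,j\le n\bigr\}\subset\R^2$;
\item[(iv)] $M$ is the Sierpiński carpet;
\item[(v)] $M$ is a Carnot group of dimension at least two, with its Carnot--Carathéodory metric.
\end{itemize}
In each of these cases $\mc F(M)$ fails the uniform approximation property.
\end{corollary}
\begin{proof}
In (i)--(iii) the space $M$ contains the finite subsets of $[0,1]^2$ uniformly.
For (ii) use a point of density, and for (iii) approximate a finite set by points of a fine grid.
The carpet contains the product of $[0,1]$ and the Cantor set.
In a Carnot group of step $l$, a line in the first layer and a different line in the last layer generate a subgroup that is bi-Lipschitz equivalent to $\R\times(\R,\abs\cdot^{1/l})$.
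So Theorem~\ref{t:main} applies in all cases.
Finally, the uniform approximation property implies the AP and passes to the dual space by Heinrich's theorem~\cite{H}.
\end{proof}

Recall that a CAT(0) group is a group acting properly and cocompactly by isometries on a proper CAT(0) space.

\begin{corollary}\label{c:groups}
Let $\Gamma$ be an infinite CAT(0) group with a word metric.
Then $\Lip_0(\Gamma)$ has the AP if and only if $\Gamma$ is hyperbolic.
\end{corollary}
\begin{proof}
Gartland \cite{G} proved that $\mc F(\Gamma)$ is isomorphic to $\ell_1$ for every infinite hyperbolic group $\Gamma$.
In that case $\Lip_0(\Gamma)$ is isomorphic to $\ell_\infty$.
If $\Gamma$ is not hyperbolic, then the CAT(0) space on which it acts contains an isometric copy of the Euclidean plane, \cite[Theorem~III.H.1.5]{BH}.
The group is quasi-isometric to that space.
By dilating finite subsets of the plane we see that $\Gamma$ contains them uniformly, and Theorem~\ref{t:main} applies.
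\end{proof}

\section{\texorpdfstring{Complemented embedding of $Z$ into Sobolev spaces}{Complemented embedding of Z into Sobolev spaces}}\label{sec:sob}

Here we use Lemma~\ref{l:skeleton} for a general $k$ and replace the functions $\chi_v$ by smooth ones.
The norm of $W^{k,\infty}(V)$ is $\max_{\abs\alpha\le k}\norm{\partial^\alpha f}_\infty$.

\begin{proof}[Proof of Theorem~\ref{t:sobolev}]
Write the points of $\R^n$ as $(x,z)\in\R\times E$, where $E=\R^{n-1}$.
Choose $z_0\in E$ and a compact interval $I_0$ of length $\de_0\le1$ such that $V$ contains the convex set $W=I_0\times\overline{U(z_0,3\de_0)}$.
Choose pairwise disjoint non-degenerate compact intervals $I_N\subset I_0$, $N\in\N$.
Fix a smooth function $\psi\colon E\to[0,1]$ that equals $1$ on $\overline{U(0,\frac32)}$ and has compact support in $U(0,2)$.
Let $c\ge1$ be a bound for its partial derivatives of order at most $k$.

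For a given $N$ apply Lemma~\ref{l:skeleton} to $D_N$, $k$, $I_N$, and $z_0$, and put
\[
\chi_v(z)=\psi\Bigl(\frac{z-z_v}{\eta_{\abs v}}\Bigr),\qquad J_Nh(x,z)=\sum_v\chi_v(z)F_v(x),\quad h\in D_N.
\]
By (a), the functions $\chi_v$ corresponding to words of the same length have disjoint supports.
Also, $\chi_v(z)\ne0$ implies that $\chi_{v|l}(z)=1$ for all $l<\abs v$, and $\chi_{w|t}(z_w)=1$ for every full word $w$.
As in the proof of Theorem~\ref{t:complemented}, the last estimate in (b) gives $\abs{\partial_x^kJ_Nh}\le\norm h$ almost everywhere.
If $j<k$ and $j+\abs\alpha\le k$, then by (b)
\[
\abs{\partial_x^j\partial_z^\alpha J_Nh}\le\sum_tc\,\eta_t^{-\abs\alpha}\,2^{-t}\eta_t^k\norm h\le c\norm h.
\]
The function $J_Nh$ is supported in $W\cap(I_N\times E)$, and these sets are pairwise disjoint.
Hence $J(h_N)=\sum_NJ_Nh_N$ defines an operator $J\colon Z_\N\to W^{k,\infty}(V)$ of norm at most $c$.

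If $f\in W^{k,\infty}(V)$, then $\partial_x^{k-1}f$ has a continuous representative, which is $\sqrt n\norm f$-Lipschitz on $W$.
Let $Q_Nf\in D_N$ be the result of applying the mapping $R$ from (c) to the restriction of this representative to the set $S$ chosen for $N$.
Then $Qf=(Q_Nf)_{N\in\N}$ defines an operator from $W^{k,\infty}(V)$ into $Z_\N$.
If $f=J(h_N)$, then the continuous representative is the disjoint sum $\sum_N\partial_x^{k-1}J_Nh_N$.
At a point $(x,z_w)$ of the set $S$ chosen for $N$ it equals $\sum_tF^{(k-1)}_{w|t}(x)$, so $Q_Nf=h_N$ by (c).
Thus $QJ=\Id$ and $Z_\N$ is isomorphic to a complemented subspace of $W^{k,\infty}(V)$.
It remains to use Theorem~\ref{t:Z}.
\end{proof}

\begin{thebibliography}{ACPP}

\bibitem[ACPP]{ACPP} G.~Alberti, M.~Csörnyei, A.~Pełczyński, and D.~Preiss, \emph{BV has the bounded approximation property}, J. Geom. Anal. \textbf{15} (2005), 1--7.

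\bibitem[BH]{BH} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, Berlin, 1999.

\bibitem[CDW]{CDW} M.~Cúth, M.~Doucha, and P.~Wojtaszczyk, \emph{On the structure of Lipschitz-free spaces}, Proc. Amer. Math. Soc. \textbf{144} (2016), 3833--3846.

\bibitem[CJ]{CJ} M.~Cúth and M.~Johanis, \emph{Isometric embedding of $\ell_1$ into Lipschitz-free spaces and $\ell_\infty$ into their duals}, Proc. Amer. Math. Soc. \textbf{145} (2017), 3409--3421.

\bibitem[D]{D} A.~M. Davie, \emph{The approximation problem for Banach spaces}, Bull. London Math. Soc. \textbf{5} (1973), 261--266.

\bibitem[DKO]{DKO} S.~J. Dilworth, D.~Kutzarova, and M.~I. Ostrovskii, \emph{Lipschitz-free spaces on finite metric spaces}, Canad. J. Math. \textbf{72} (2020), 774--804.

\bibitem[E]{E} P.~Enflo, \emph{A counterexample to the approximation problem in Banach spaces}, Acta Math. \textbf{130} (1973), 309--317.

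\bibitem[G]{G} C.~Gartland, \emph{Hyperbolic metric spaces and stochastic embeddings}, Forum Math. Sigma \textbf{13} (2025).

\bibitem[GK]{GK} G.~Godefroy and N.~J. Kalton, \emph{Lipschitz-free Banach spaces}, Studia Math. \textbf{159} (2003), 121--141.

\bibitem[GO]{GO} G.~Godefroy and N.~Ozawa, \emph{Free Banach spaces and the approximation properties}, Proc. Amer. Math. Soc. \textbf{142} (2014), 1681--1687.

\bibitem[HLP]{HLP} P.~Hájek, G.~Lancien, and E.~Pernecká, \emph{Approximation and Schur properties for Lipschitz free spaces over compact metric spaces}, Bull. Belg. Math. Soc. Simon Stevin \textbf{23} (2016), 63--72.

\bibitem[HR]{HR} P.~Hájek and T.~Russo, \emph{Projecting Lipschitz functions onto spaces of polynomials}, Mediterr. J. Math. \textbf{19} (2022).

\bibitem[H]{H} S.~Heinrich, \emph{Ultraproducts in Banach space theory}, J. Reine Angew. Math. \textbf{313} (1980), 72--104.

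\bibitem[J]{J} P.~W. Jones, \emph{BMO and the Banach space approximation problem}, Amer. J. Math. \textbf{107} (1985), 853--893.

\bibitem[K]{K} S.~V. Kislyakov, \emph{Sobolev imbedding operators and the nonisomorphism of certain Banach spaces}, Funct. Anal. Appl. \textbf{9} (1975), 290--294.

\bibitem[LP]{LP} G.~Lancien and E.~Pernecká, \emph{Approximation properties and Schauder decompositions in Lipschitz-free spaces}, J. Funct. Anal. \textbf{264} (2013), 2323--2334.

\bibitem[NS]{NS} A.~Naor and G.~Schechtman, \emph{Planar earthmover is not in $L_1$}, SIAM J. Comput. \textbf{37} (2007), 804--826.

\bibitem[NW]{NW} N.~Nisan and A.~Wigderson, \emph{Hardness vs randomness}, J. Comput. System Sci. \textbf{49} (1994), 149--167.

\bibitem[O]{O} OpenAI, \emph{A uniformly discrete counterexample to bounded approximation in Lipschitz-free spaces}, preprint, 2026, \texttt{github.com/openai/math}.

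\bibitem[S]{S} A.~Szankowski, \emph{A Banach lattice without the approximation property}, Israel J. Math. \textbf{24} (1976), 329--337.

\end{thebibliography}
\end{document}
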